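\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{assumption}{Assumption}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vc}{\operatorname{vec}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Vg}{V_{\mathsf{gel}}}

\title{\textbf{The Efficiency Bound for Linear Models\\ with Many Weak Moment Conditions}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper finds the semiparametric efficiency bound for linear moment models with many weak moments, including instrumental variable regression with heteroskedastic errors of unknown distribution. The bound is a local asymptotic minimax bound and covers all estimators. With one coefficient, it equals the variance that Newey and Windmeijer (2009) derived for generalized empirical likelihood (GEL), so the extra term in that variance cannot be avoided. With two coefficients, the bound can be strictly smaller, and GEL is then not minimax. For any number of coefficients we express the bound through a convex program, and we construct one feasible estimator that comes arbitrarily close to it for all linear combinations at once. Under bounded fourth moments, the number of moment conditions need only be of smaller order than the sample size.
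\end{abstract}

\section{Introduction}

Many empirical designs supply a large number of moment conditions, each of which says little about the parameter of interest. When the number $K$ of moments is fixed and identification is strong, the best attainable precision is known. It is the inverse of the concentration matrix $H$ (Chamberlain, 1987). When $K$ is comparable to $H$, this approximation fails. Newey and Windmeijer (2009, NW hereafter) show that the generalized empirical likelihood (GEL) estimators, which include empirical likelihood and continuous updating, are then asymptotically normal with variance
\begin{equation}\label{eq:gel}
\Vg=H^{-1}+H^{-1}\Lambda H^{-1}.
\end{equation}
Here $\Lambda$ is of order $K$ and measures the noise in the sample Jacobian. Is the second term a defect of GEL, or must every estimator pay it? To our knowledge, this question has been answered only under Gaussian homoskedastic errors or within restricted classes of estimators.

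This paper answers it for moments that are linear in the parameter, with no restriction on the estimator and no parametric assumption on the data. We define a variance $V^{*}(c)$ for each linear combination $c'\theta$. Theorem~\ref{thm:lower} shows that no estimator has smaller worst-case risk over any neighborhood of the data distribution, even though the neighborhood holds $H$ and the covariance matrix of the data nearly fixed. Theorem~\ref{thm:upper} shows that this bound is sharp. Theorem~\ref{thm:gel} compares it with (\ref{eq:gel}). The two agree with a single coefficient, whatever the heteroskedasticity. They also agree under homoskedasticity. With two coefficients and heteroskedastic first-stage errors they can differ, and our estimator then improves on GEL throughout the neighborhood.

The lower bound reweights the data distribution so that the moment conditions hold exactly at a prescribed parameter and a randomly drawn Jacobian. We bound the Fisher information of the resulting mixture by subtracting a control variate from the score. No Gaussian approximation in dimension $K$ is needed, which is why $K/n\to0$ suffices.

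\textbf{Related literature.} Many-instrument and many-moment asymptotics were developed by Bekker (1994), Chao and Swanson (2005), Han and Phillips (2006) and NW, among others. Hausman et al.\ (2012) give estimators that are robust to heteroskedasticity, and Mikusheva and Sun (2022) show that $H/\sqrt K\to\infty$ is needed for consistent testing. For the homoskedastic Gaussian model, Hahn (2002) studies efficiency bounds, and Chamberlain (2007) and Chioda and Jansson (2009) obtain optimality results from rotation invariance. That invariance is lost under heteroskedasticity. NW, Anderson, Kunitomo and Matsushita (2010) and Koles\'ar (2018) compare variances within classes of estimators. Gaussian priors on the first stage appear in Chamberlain and Imbens (2004). Andrews and Mikusheva (2022) use priors proportional to the noise covariance in weakly identified models, and our least favorable prior has this form when there is one coefficient. Our estimator combines the jackknife of Angrist, Imbens and Krueger (1999) with the orthogonalized Jacobian of Kleibergen (2005).

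\textbf{Organization.} Section~\ref{sec:model} sets out the model. Section~\ref{sec:method} defines the bound and the estimator. Section~\ref{sec:prop} states the three theorems, and Section~\ref{sec:conc} discusses their scope. All proofs are in the appendices.

\textbf{Notation.} $|\cdot|$ is the Euclidean norm, $\|\cdot\|$ the operator norm and $\preceq$ the semidefinite order. Orders of magnitude for matrices refer to the operator norm. For $b\in\R^p$ let $L_b=b'\otimes I_K$, so that $L_b\vc\Pi=\Pi b$ for a $K\times p$ matrix $\Pi$. If $S$ is a $Kp\times Kp$ matrix with $K\times K$ blocks $S_{jk}$, then $\tau(S)$ is the $p\times p$ matrix with entries $\tr S_{jk}$. Thus $b'\tau(S)b=\tr(L_bSL_b')$. For $S\succeq0$ and $\Gamma\succ0$, the parallel sum (Anderson and Duffin, 1969) is
\[
S:\Gamma=S-S(S+\Gamma)^{-1}S=\Gamma-\Gamma(S+\Gamma)^{-1}\Gamma .
\]
The letter $C$ denotes constants that depend only on $p$ and on the constant $\kappa$ below.

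\section{Many weak moment conditions}\label{sec:model}

We observe $n$ i.i.d.\ copies of $W=(a',(\vc B)')'$, where $a\in\R^K$ and $B$ is $K\times p$ with columns $B_1,\dots,B_p$. The distribution $P$ of $W$ and the number $K$ depend on $n$, while $p$ is fixed. The parameter $\theta=\theta_P\in\R^p$ satisfies
\[
\E\,g(\theta)=0,\qquad g(\theta)=a-B\theta .
\]
Regression of $y$ on $x$ with instruments $z$ is the case $a=zy$, $B=zx'$. Write $g=g(\theta_P)$ and
\begin{gather*}
\Omega=\Var(g),\qquad \Pi=\sqrt n\,\Omega^{-1/2}\E B,\qquad \pi=\vc\Pi,\qquad H=\Pi'\Pi,\\
D=\Cov\big(\vc(\Omega^{-1/2}B),\Omega^{-1/2}g\big),\qquad
\Gamma=\Var\big(\vc(\Omega^{-1/2}B)-D\Omega^{-1/2}g\big).
\end{gather*}
So $\Gamma$ is the covariance of the part of the Jacobian that is uncorrelated with the moments. The matrix in (\ref{eq:gel}) is $\Lambda=\tau(\Gamma)$.

Fix $\kappa\ge1$ and sequences $\zeta=\zeta_n\ge1$ and $\rho=\rho_n\in(0,1]$.

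\begin{assumption}\label{as:dist}
(a) $\E g(\theta)=0$ for some $|\theta|\le\kappa$; (b) the eigenvalues of $\Var(W)$ and of $H/(\rho K)$ lie in $[1/\kappa,\kappa]$; (c) $\E(u'(W-\E W))^4\le\zeta$ for every unit vector $u$.
\end{assumption}

\begin{assumption}\label{as:rate}
(a) $K\to\infty$ and $\zeta K/n\to0$; (b) either $\rho=1$, or $p=1$ and $\rho\sqrt K\to\infty$.
\end{assumption}

Let $\mathcal M_n$ be the set of distributions that satisfy Assumption~\ref{as:dist}. When $\rho=1$, the two terms in (\ref{eq:gel}) have the same order. For $p=1$ we also allow any weaker identification with $H/\sqrt K\to\infty$. If $\zeta$ is bounded, Assumption~\ref{as:rate}(a) asks only that $K/n\to0$. If instead $|W|^2=O(K)$ almost surely, as with group dummies and bounded variables, then $K^2/n\to0$ suffices.

We use two consequences of Assumption~\ref{as:dist} throughout. The eigenvalues of $\Omega$ and $\Gamma$ lie in $[1/C,C]$. Also, $\Omega^{-1/2}$, $D$ and $\Gamma$ are bounded Lipschitz functions of $(\theta,\Var(W))$, with constants free of $K$.

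\section{The bound and the estimator}\label{sec:method}

\subsection{A least favorable Jacobian}

The definition is motivated by the following experiment. Suppose that $\pi$ were drawn from $\mathrm N(0,S)$ and observed with $\mathrm N(0,\Gamma)$ noise. Its posterior variance would be $S:\Gamma$, and only its posterior mean could serve as an instrument. Accordingly, let
\[
\mathcal S(H)=\{S\succeq0:\tau(S)=H\},\qquad \mathcal I(S)=H-\tau(S:\Gamma).
\]
The set $\mathcal S(H)$ is compact and convex. For $b,c\in\R^p$ define
\begin{equation}\label{eq:V}
q(b)=\min_{S\in\mathcal S(H)}b'\mathcal I(S)b,\qquad
V^*(c)=\max_{S\in\mathcal S(H)}c'\mathcal I(S)^{-1}c=\max_{b\ne0}\frac{(b'c)^2}{q(b)}.
\end{equation}
The first problem is a convex program. We write $V^*_P$ when the distribution matters.

\begin{lem}\label{lem:basic}
For all $S\in\mathcal S(H)$ we have $\Vg^{-1}\preceq\mathcal I(S)\preceq H$. If $p=1$, the first inequality is an equality at $S=(H/\Lambda)\Gamma$. Under Assumptions~\ref{as:dist} and \ref{as:rate}, $q(b)/(\rho^2K)\in[1/C,C]$ for every unit vector $b$.
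\end{lem}

\subsection{Minimax instruments}

A $K\times Kp$ matrix $A$ turns the estimated Jacobian into a vector of weights on the moments. For each unit vector $b$, let $A_b$ solve
\begin{equation}\label{eq:Ab}
\min_A\ \max_{S\in\mathcal S(H)}\ \tr\{(L_b-A)S(L_b-A)'\}+\tr(A\Gamma A').
\end{equation}
The objective is strictly convex and coercive in $A$, so $A_b$ exists and is unique.

\begin{lem}\label{lem:matrix}
Let $K\ge p$ and $|b|=1$, and let the eigenvalues of $H/K$ and $\Gamma$ lie in $[1/C,C]$.

(a) $\|A_b\|\le C$, and every $K\times p$ matrix $\Pi$ with $\Pi'\Pi=H$ satisfies
\[
2(A_b\pi)'\Pi b-|A_b\pi|^2-\tr(A_b\Gamma A_b')\ge q(b).
\]

(b) For $\epsilon\in(0,1)$ there is $S\in\mathcal S(H)$ with eigenvalues in $[\epsilon/C,C/\epsilon]$ and $b'\mathcal I(S)b\le(1+C\epsilon)q(b)$.

(c) If $H/K$ and $\Gamma$ are each perturbed by at most a small $\delta$, then $q(b)$ changes by at most $C\delta K$.
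\end{lem}

\subsection{The estimator}\label{sec:est}

For a subsample of size $m$ and vector-valued variables $x$ and $y$, define the jackknife product
\[
\langle x,y\rangle=\frac{n}{m(m-1)}\sum_{i\ne j}x_i'y_j .
\]
It is unbiased for $n(\E x)'(\E y)$. Set aside three pilot samples, each of size
\[
n_0=\big\lceil n\max\{(\rho\sqrt K)^{-1/2},(\zeta K/n)^{1/2}\}\big\rceil=o(n).
\]
\begin{enumerate}
\item On the first, solve $\langle B_j,g(\tilde\theta)\rangle=0$, $j=1,\dots,p$, for $\tilde\theta$.
\item On the second, compute an estimator $\tilde\Sigma$ of $\Var(W)$ that is uniformly consistent in operator norm. Appendix~\ref{app:upper} gives one. Let $\tilde\Omega,\tilde D,\tilde\Gamma$ be the values implied by $(\tilde\theta,\tilde\Sigma)$. Put $\tilde B=\tilde\Omega^{-1/2}B$ and $\tilde g(\cdot)=\tilde\Omega^{-1/2}g(\cdot)$.
\item On the third, compute $\tilde H_{jk}=\langle\tilde B_j,\tilde B_k\rangle$.
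\end{enumerate}
All remaining products use the other $n_1=n-3n_0$ observations. Let $U=\vc\tilde B-\tilde D\tilde g(\tilde\theta)$. If $p=1$, the estimator is
\[
\hat\theta=\langle U,\tilde g(0)\rangle/\langle U,\tilde B\rangle .
\]
If $p\ge2$, fix a small $\eta>0$ and a finite $\eta$-net $\{b_l\}$ of the unit sphere in $\R^p$. Let $A_l$ solve (\ref{eq:Ab}) for $(b_l,\tilde H,\tilde\Gamma)$, and define
\begin{gather*}
\hat m_l(\theta)=\langle A_lU,\tilde g(\theta)\rangle,\qquad \hat J_{lj}=\langle A_lU,\tilde B_j\rangle,\\
\hat\Xi_{lk}=\langle A_lU,A_kU\rangle+\tr(A_l\tilde\Gamma A_k')+\eta K\,1\{l=k\}.
\end{gather*}
This reduces the $K$ weak moments to a fixed number of over-identifying moments, which we combine by
\[
\hat\theta=(\hat J'\hat\Xi^{-1}\hat J)^{-1}\hat J'\hat\Xi^{-1}\hat m(0).
\]
If any step is undefined, set $\hat\theta=0$.

\section{Efficiency properties}\label{sec:prop}

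Instrumental variable estimators need not have moments, so we use the truncated loss $\ell_M(x)=\min\{x^2,M\}$ and let $M$ grow.

\subsection{Lower bound}

For $P\in\mathcal M_n$ and $\delta>0$, let $\mathcal N(P,\delta)$ be the set of distributions $Q$ that satisfy the moment conditions at some $\theta_Q$ and for which
\begin{gather*}
\tfrac12\le dQ/dP\le\tfrac32,\qquad \E_P(dQ/dP-1)^2\le\delta,\qquad|\theta_Q-\theta_P|\le\delta,\\
\|\Var_Q(W)-\Var_P(W)\|\le\delta,\qquad\|H_Q-H_P\|\le\delta\rho K .
\end{gather*}

\begin{thm}\label{thm:lower}
Suppose that Assumption~\ref{as:rate} holds and $P=P_n\in\mathcal M_n$. For all $c\ne0$, $\delta>0$ and $M>0$,
\[
\liminf_{n\to\infty}\ \inf_{\hat\psi}\ \sup_{Q\in\mathcal N(P,\delta)}\E_Q\,\ell_M\!\left(\frac{\hat\psi-c'\theta_Q}{\sqrt{V_P^*(c)}}\right)\ge\frac1{1+40/M},
\]
where the infimum is over all estimators, including those that depend on $P$.
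\end{thm}

\begin{rem}
Every $Q$ in the neighborhood has the same support as $P$. The theorem therefore applies within the instrumental variable model, and it allows discrete outcomes and treatments.
\end{rem}

\begin{rem}
The proof uses alternatives at $\chi^2$-divergence $O(\rho K/n)$ from $P$, which is larger than the usual $O(1/n)$. This is necessary. In a neighborhood of the usual size the direction of $\Pi$ is essentially known, and the infeasible estimator that uses it has variance $H^{-1}$.
\end{rem}

\subsection{Attaining the bound}

\begin{thm}\label{thm:upper}
Suppose that Assumption~\ref{as:rate} holds. For all $c\ne0$, all $M>0$ and all sufficiently small $\eta$,
\[
\limsup_{n\to\infty}\ \sup_{Q\in\mathcal M_n}\E_Q\,\ell_M\!\left(\frac{c'(\hat\theta-\theta_Q)}{\sqrt{V_Q^*(c)}}\right)\le1+C\eta .
\]
If $p=1$, the right-hand side can be replaced by $1$.
\end{thm}

\begin{rem}
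The two theorems determine the local minimax risk exactly. For small $\delta$, the members of $\mathcal N(P,\delta)$ satisfy Assumption~\ref{as:dist} with $(2\kappa,C\zeta)$ in place of $(\kappa,\zeta)$. They also satisfy $V^*_Q/V^*_P=1+O(\delta)$, by Lemma~\ref{lem:basic} if $p=1$ and by Lemma~\ref{lem:matrix}(c) otherwise. Since $\eta$ is arbitrary, the minimax risk in Theorem~\ref{thm:lower} tends to $1$ as $n\to\infty$, then $\delta\to0$, and then $M\to\infty$. The estimator depends on neither $c$ nor $P$.
\end{rem}

\subsection{Connection to generalized empirical likelihood}

\begin{thm}\label{thm:gel}
(a) We always have $V^*(c)\le c'\Vg c$. Equality holds for all $c$ if $p=1$, if $H$ is proportional to $\Lambda$, or if $\Gamma$ is the Kronecker product of a $p\times p$ matrix and a $K\times K$ matrix.

(b) There are instrumental variable models with $p=2$ that satisfy Assumptions~\ref{as:dist} and \ref{as:rate}, and a fixed $c$, such that $\limsup_nV^*(c)/(c'\Vg c)<1$.
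\end{thm}

\begin{rem}
With one coefficient, the efficiency bound is $1/H+\Lambda/H^2$. With a linear first stage and homoskedastic errors, $\Gamma$ is a Kronecker product up to a negligible error, so (\ref{eq:gel}) is again the bound. These are minimax statements. They do not rule out gains at special Jacobians, such as sparse ones.
\end{rem}

\begin{rem}
The variance (\ref{eq:gel}) corresponds to matrices of the form $A=L_\alpha$, which apply the same combination $\alpha$ of the Jacobian's columns to every moment. In the example behind part (b), there are two groups of instruments, and each measures a different first stage accurately. Using a different combination in each group lowers the variance, however the strength $H$ is divided between the groups.
\end{rem}

\section{Conclusion and further discussion}\label{sec:conc}

We have found the local minimax variance for linear models with many weak moments. It confirms the efficiency of the GEL variance for one coefficient and refutes it in general.

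The model here imposes only the unconditional moments. Under independence or conditional mean restrictions the model is smaller, and the bound may be lower. We have not treated nonlinear moments, $K$ proportional to $n$, or several coefficients whose strength is not of order $K$.

\appendix

\section{Proofs of Lemmas \ref{lem:basic} and \ref{lem:matrix}}

Completing the square gives, for any conformable matrix $L$,
\begin{equation}\label{eq:var}
\tr\{L(S:\Gamma)L'\}=\min_A\big[\tr\{(L-A)S(L-A)'\}+\tr(A\Gamma A')\big].
\end{equation}
The minimizer is $A=LS(S+\Gamma)^{-1}$. Taking $L$ to be a row vector shows that the parallel sum is monotone and concave in $(S,\Gamma)$. It is also homogeneous of degree one, and $0\preceq S:\Gamma\preceq\Gamma$.

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
In (\ref{eq:var}) take $L=L_b$ and restrict $A$ to the form $L_\alpha$. Then
\[
b'\tau(S:\Gamma)b\le\min_\alpha\{(b-\alpha)'H(b-\alpha)+\alpha'\Lambda\alpha\}=b'(H:\Lambda)b .
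\]
Since $H-H:\Lambda=H(H+\Lambda)^{-1}H=\Vg^{-1}$, the first inequality follows. The second holds because $S:\Gamma\succeq0$. If $H=r\Lambda$ for a scalar $r$, then $S=r\Gamma$ gives $\tau(S:\Gamma)=r\Lambda/(1+r)=H:\Lambda$. This covers $p=1$. Finally, the eigenvalues of $\Vg^{-1}$ are of exact order $\rho^2K$, and so are those of $H$ when $\rho=1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:matrix}]
(a) The objective in (\ref{eq:Ab}) is convex in $A$ and affine in $S$, and $\mathcal S(H)$ is compact and convex. By the minimax theorem and (\ref{eq:var}), its value is $b'Hb-q(b)$. If $\Pi'\Pi=H$, then $\pi\pi'\in\mathcal S(H)$, so
\[
|\Pi b-A_b\pi|^2+\tr(A_b\Gamma A_b')\le b'Hb-q(b).
\]
Expanding the square gives the stated inequality.

The display also gives $|(L_b-A_b)\pi|\le C\sqrt K$ for all $\Pi=OH^{1/2}$ with $O'O=I_p$. By convexity this extends to all $O$ with $\|O\|\le1$, and hence to all $\pi$ with $|\pi|\le\sqrt K/C$. Thus $\|A_b\|\le C$.

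(b) Let $S^\circ$ attain $q(b)$. Split its spectral decomposition as $S_0+S_1$, where $S_1$ carries the eigenvalues above $1/\epsilon$. The rank of $S_1$ is at most $\epsilon\tr H$. The matrix
\[
S^\circ:\Gamma-S_0:\Gamma=\Gamma\{(S_0+\Gamma)^{-1}-(S^\circ+\Gamma)^{-1}\}\Gamma
\]
has at most the same rank and lies between $0$ and $\Gamma$. So its trace is at most $C\epsilon K$. Put
\[
S=(1-\epsilon)\{S_0+\tau(S_1)\otimes I_K/K\}+\epsilon H\otimes I_K/K .
\]
Then $S\in\mathcal S(H)$ and its eigenvalues lie in the required range. Since $S\succeq(1-\epsilon)S_0$, we have $S:\Gamma\succeq(1-\epsilon)(S_0:\Gamma)$. Hence $b'\mathcal I(S)b\le q(b)+C\epsilon K$, and $q(b)\ge K/C$.

(c) Let $(\bar H,\bar\Gamma)$ be the perturbed pair. Put $G=(\bar H^{1/2}H^{-1/2})\otimes I_K=I+O(\delta)$. If $S\in\mathcal S(H)$, then $GSG'\in\mathcal S(\bar H)$, and
\[
(GSG'):\bar\Gamma=G\{S:(G^{-1}\bar\Gamma G'^{-1})\}G'\succeq(1-C\delta)\,G(S:\Gamma)G'\succeq S:\Gamma-C\delta I .
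\]
So the perturbed value is at most $q(b)+C\delta K$. Exchanging the two pairs gives the reverse bound.
\end{proof}

\section{Proof of Theorem \ref{thm:lower}}

We first record a calculation. Let $(x_i,y_i)$ be i.i.d.\ with mean zero, and write $\Sigma_x=\E xx'$, $\Sigma_y=\E yy'$ and $\Sigma_{yx}=\E yx'$. For a fixed matrix $N$, the sum $n^{-1}\sum_{i\ne j}x_i'Ny_j$ has mean zero, is uncorrelated with every function of a single observation, and has variance
\begin{equation}\label{eq:off}
(1-1/n)\{\tr(N'\Sigma_xN\Sigma_y)+\tr(N\Sigma_{yx}N\Sigma_{yx})\}.
\end{equation}
The diagonal part satisfies
\begin{equation}\label{eq:diag}
\E\Big(\frac1n\sum_ix_i'Ny_i\Big)=\tr(N\Sigma_{yx}),\qquad
\Var\Big(\frac1n\sum_ix_i'Ny_i\Big)\le\frac{\|N\|^2\,\E|x|^2|y|^2}n .
\end{equation}

Replace $(a,B)$ by $(\Omega^{-1/2}g(\theta_P),\Omega^{-1/2}B)$. This linear map and its inverse are bounded. It shifts $\theta$ and leaves $H$ unchanged. We may therefore assume that $\theta_P=0$ and $\Omega=I$. Under $P$, the vector
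\[
Y=\begin{pmatrix}a\\ \Gamma^{-1/2}(\vc B-\E_P\vc B-Da)\end{pmatrix}
\]
has mean zero and identity covariance, and $\E_P(u'Y)^4\le C\zeta|u|^4$.

Let $b$ be a unit vector with $V^*_P(c)=(b'c)^2/q(b)$, and fix $\epsilon\in(0,1)$. Choose $S$ by Lemma~\ref{lem:basic} if $p=1$ and by Lemma~\ref{lem:matrix}(b) otherwise. In both cases the eigenvalues of $S$ are of exact order $\rho$, and $b'\mathcal I(S)b\le(1+C\epsilon)q(b)$. In this appendix the constants in $O(\cdot)$ may depend on $\epsilon$ and $M$.

\medskip\noindent\textbf{Step 1: reweighting to a prescribed mean.}
Fix a smooth function $\chi$ with $\chi(x)=x$ for $|x|\le1/8$, $|\chi|\le1/4$ and derivative $0\le\dot\chi\le1$. The weights
\[
f_\lambda=1+\chi(\lambda'Y)-\E_P\chi(\lambda'Y)\in[1/2,3/2]
\]
define a distribution under which $Y$ has mean $m(\lambda)=\E_PY\chi(\lambda'Y)$. The derivative of this map is $\dot m(\lambda)=\E_PYY'\dot\chi(\lambda'Y)$. Since $1-\dot\chi(x)\le64x^2$, we have $\|\dot m(\lambda)-I\|\le C\zeta|\lambda|^2$.

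We need only means with $|m|^2=O(\rho K/n)$. Put $\omega^2=\zeta\rho K/n$, which is $o(\rho)$. For large $n$, the contraction principle shows that each such $m$ equals $m(\lambda)$ for a unique $|\lambda|\le2|m|$. This $\lambda$ is continuously differentiable in $m$. Call the resulting distribution $Q_m$. Its score with respect to $m$ is
\[
s=\dot m(\lambda)^{-1}\{Y\dot\chi(\lambda'Y)-\E_PY\dot\chi(\lambda'Y)\}/f_\lambda .
\]
Under $Q_m$,
\begin{equation}\label{eq:score}
\begin{gathered}
\E s=0,\qquad \E sY'=I,\qquad\|\E(s-Y)(s-Y)'\|=O(\omega^2),\\
\|\Var(Y)-I\|=O(\omega),\qquad\E|s|^4+\E|Y|^4=O(\zeta K^2).
\end{gathered}
\end{equation}
The two identities and the last bound follow from the formula for $s$. For the other two, use $|f_\lambda-1|\le|\lambda'Y|+|\lambda|$ and $|1-\dot\chi(x)|\le8|x|$. For a unit vector $u$ and $u_1=\dot m(\lambda)^{-1}u$, these give
\[
|u'(s-Y)|\le C\{|u_1'Y|(|\lambda'Y|+|\lambda|)+|\lambda|\}+|(u_1-u)'Y| .
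\]
By Cauchy--Schwarz, the right side has $L^2$ norm $O(\sqrt\zeta|\lambda|)$. Likewise $|\E_P(u'Y)^2(f_\lambda-1)|=O(\sqrt\zeta|\lambda|)$. We also note that $\E_P(f_\lambda-1)^2\le|\lambda|^2\to0$.

\medskip\noindent\textbf{Step 2: a submodel and a prior.}
Let $\bar t=\{M/(4q(b))\}^{1/2}$, which tends to zero by Lemma~\ref{lem:basic}. For $|t|\le\bar t$, put
\[
F=t(I-tL_bD)^{-1}L_b,\qquad\dot F=\partial F/\partial t=(I-tL_bD)^{-2}L_b .
\]
Then $F=o(1)$ and $\dot F=L_b+o(1)$. For $\gamma\in\R^{Kp}$ with $|\gamma|^2\le3\tr H$, let $Q_{t,\gamma}=Q_m$, where
\[
\sqrt n\,m=\begin{pmatrix}F\gamma\\ \Gamma^{-1/2}(\gamma-\pi_P)\end{pmatrix}.
\]
Under $Q_{t,\gamma}$ we have $\sqrt n\,\E a=F\gamma$ and $\sqrt n\,\E\vc B=\gamma+DF\gamma$. Since $F=tL_b(I+DF)$, the moment conditions hold exactly at $\theta=tb$.

Fix a smooth $h$ with values in $[0,1]$, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Give $\gamma$ the density $\nu$ proportional to $h(|\gamma|^2/\tr H)^2$ times the $\mathrm N(0,S)$ density. Under $\mathrm N(0,S)$, we have $\tau(\gamma\gamma')=H+O_p(\rho\sqrt K)$. Hence $\nu$ is at most $1+o(1)$ times the Gaussian density. Together with Step 1, this shows that
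\begin{equation}\label{eq:member}
\inf_{|t|\le\bar t}\ \nu\{\gamma:Q_{t,\gamma}\in\mathcal N(P,\delta)\}\to1 .
\end{equation}
Moreover $\nabla\log\nu=-S^{-1}\gamma+e$, where $e=4\dot h\gamma/(h\tr H)$ satisfies $\E_\nu|e|^2=O(1/(\rho K))$.

\medskip\noindent\textbf{Step 3: the information in the mixture.}
Let $\bar I(t)$ be the Fisher information of the mixture $\int Q_{t,\gamma}^{\,n}\,\nu(\gamma)d\gamma$. We claim that, uniformly in $|t|\le\bar t$,
\begin{equation}\label{eq:info}
\bar I(t)\le b'\mathcal I(S)b+o(\rho^2K).
\end{equation}
Let $p_t$ be the joint density of $\gamma$ and the data. Partition $n^{-1/2}\sum_is(W_i)$ as $(T_1',T_2')'$, conformably with $Y$. Then
\[
\partial_t\log p_t=(\dot F\gamma)'T_1,\qquad
\nabla_\gamma\log p_t=F'T_1+\Gamma^{-1/2}T_2-S^{-1}\gamma+e .
\]
The score of the mixture is $\E(\partial_t\log p_t\mid\text{data})$. Because $p_t$ is continuously differentiable and compactly supported in $\gamma$, we have $\E(\nabla_\gamma\log p_t\mid\text{data})=0$. We use this gradient as a control variate, as Assaraf and Caffarel (1999) do in simulation. For any function $v$ of the data, Jensen's inequality gives
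\[
\bar I(t)\le\E Z^2,\qquad Z=\partial_t\log p_t+v'\nabla_\gamma\log p_t .
\]

Write $X=n^{-1/2}\sum_ia_i=F\gamma+\xi$, so that $\xi$ is centered given $\gamma$. Put
\[
R=S:\Gamma,\qquad v=R\dot F'X,\qquad A=\dot FR\Gamma^{-1}=\dot FS(S+\Gamma)^{-1}.
\]
Both $R$ and $A$ are $O(\rho)$, and $\dot FRS^{-1}=\dot F-A$. Substitution gives $Z=Z_0+\dots+Z_5$, where
\begin{align*}
Z_0&=\xi'A\gamma+\xi'A\Gamma^{1/2}T_2, &
Z_1&=(\dot F\gamma)'(T_1-\xi),\\
Z_2&=(F\gamma)'(\dot FRF'T_1+A\Gamma^{1/2}T_2), &
Z_3&=\xi'\dot FRF'T_1-\tr(\dot FRF'),\\
Z_4&=\tr(\dot FRF')-\gamma'F'\dot FRS^{-1}\gamma, &
Z_5&=X'\dot FRe .
\end{align*}
Recall that $|\gamma|^2=O(\rho K)$. We bound the last five terms using (\ref{eq:score}).
\begin{itemize}
\item $\E Z_1^2=O(\rho K\omega^2)$ and $\E Z_2^2=O(t^2\rho^3K)$.
\item The upper-left block of $\E sY'$ is $I$. So by (\ref{eq:off}) and (\ref{eq:diag}), $Z_3$ is centered given $\gamma$, and $\E Z_3^2=O\{t^2\rho^2(K+\zeta K^2/n)\}$.
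\item Under $\mathrm N(0,S)$, $Z_4$ is a centered quadratic form with variance $O(t^2\rho^2K)$. The same bound holds for its second moment under $\nu$.
\item $\E Z_5^2=O\{\rho^2(1+t^2\rho K)\E|e|^2\}$.
\end{itemize}
Each of these is $o(\rho^2K)$.

For $Z_0$, the lower-left block of $\E sY'$ is zero. Hence the diagonal part of $\xi'A\Gamma^{1/2}T_2$ is centered with variance $O(\rho^2\zeta K^2/n)=o(\rho^2K)$, and the second trace in (\ref{eq:off}) vanishes. Therefore
\[
\E(Z_0^2\mid\gamma)=|A\gamma|^2+\tr(A\Gamma A')+o(\rho^2K).
\]
Averaging over $\gamma$ bounds $\E Z_0^2$ by $\tr\{A(S+\Gamma)A'\}+o(\rho^2K)$. Finally,
\[
\tr\{A(S+\Gamma)A'\}=\tr\{\dot FS(S+\Gamma)^{-1}S\dot F'\}=b'\mathcal I(S)b+o(\rho^2K).
\]
This proves (\ref{eq:info}).

\medskip\noindent\textbf{Step 4: the risk bound.}
Give $t$ the squared-cosine density on $[-\bar t,\bar t]$ that vanishes only at the endpoints. Its Fisher information is less than $10/\bar t^2=40q(b)/M$. The van Trees inequality (Gill and Levit, 1995) says that the Bayes mean squared error is at least the reciprocal of the average information in the data plus the information in the prior. It applies because the mixture density is positive and continuously differentiable in $t$, with a centered, square-integrable score. By (\ref{eq:info}), every estimator $\hat t$ satisfies
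\[
q(b)\,\E(\hat t-t)^2\ge\{1+C\epsilon+40/M+o(1)\}^{-1}.
\]
Given $\hat\psi$, let $\hat t$ be the projection of $\hat\psi/(b'c)$ onto $[-\bar t,\bar t]$. Since $4\bar t^2q(b)=M$,
\[
q(b)(\hat t-t)^2\le\ell_M\big((\hat\psi-t\,c'b)/\sqrt{V^*_P(c)}\big).
\]
The loss is bounded, so by (\ref{eq:member}) the distributions outside $\mathcal N(P,\delta)$ contribute $o(1)$ to the Bayes risk. Let $n\to\infty$ and then $\epsilon\to0$. \qed

\section{Proof of Theorem \ref{thm:upper}}\label{app:upper}

It suffices to consider an arbitrary sequence $Q\in\mathcal M_n$. Note that $|\E W|^2=O(\rho K/n)$. Let $x$ and $y$ be linear functions of $W$ whose coefficient matrices are bounded. Splitting $\langle x,y\rangle$ into its mean, its linear part and a part of the form (\ref{eq:off}) gives, on a subsample of size $m$,
\begin{equation}\label{eq:ustat}
\Var\langle x,y\rangle=O(\rho Kn/m+Kn^2/m^2).
\end{equation}
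This is $o(\rho^2K^2)$ for $m\ge n_0$.

\medskip\noindent\textbf{The pilots.}
The eigenvalues of $n(\E B)'\E B$ are of exact order $\rho K$, so (\ref{eq:ustat}) gives $\tilde\theta-\theta=o_p(1)$.

For $\tilde\Sigma$ we can use medians of means (see Lugosi and Mendelson, 2019). Let $d=K(p+1)$, and take a $1/4$-net of the unit sphere in $\R^d$ with at most $9^d$ points. Divide the second pilot sample into $24d$ groups of nearly equal size. For each $u$ in the net, take the median of the group means of $(u'W)^2$. By the inequalities of Chebyshev and Hoeffding, it is within $C(\zeta d/n_0)^{1/2}=o(1)$ of $\E(u'W)^2$, except with probability $e^{-3d}$. A union bound makes this hold on the whole net with probability tending to one. Let $\tilde\Sigma$ be a symmetric matrix that minimizes the largest distance between $u'\tilde\Sigma u$ and these medians. The norm of a symmetric matrix is at most twice the largest absolute value of its quadratic form on the net. Since $|\E W|\to0$, it follows that $\tilde\Sigma-\Var(W)=o_p(1)$.

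Applying (\ref{eq:ustat}) conditionally on the first two pilots gives $\tilde H=H+o_p(\rho K)$. From now on we condition on the pilots. We work on an event of probability tending to one on which $|\tilde\theta-\theta|$, $\|\tilde\Sigma-\Var(W)\|$ and $\|\tilde H-H\|/(\rho K)$ are below a deterministic sequence that tends to zero. On this event,
\begin{equation}\label{eq:pilot}
\begin{gathered}
\sqrt n\,\E U=\pi+o(\sqrt{\rho K}),\qquad\sqrt n\,\E\tilde B=\Pi+o(\sqrt{\rho K}),\qquad\E\tilde g(\theta)=0,\\
\Var(U)=\Gamma+o(1),\qquad\Var(\tilde g(\theta))=I+o(1),\qquad\Cov(U,\tilde g(\theta))=o(1).
\end{gathered}
\end{equation}

\medskip\noindent\textbf{The moments.}
For a bounded matrix $A$,
\[
\langle AU,\tilde g(\theta)\rangle=\frac n{n_1}\sum_j(A\,\E U)'\tilde g_j(\theta)+\frac n{n_1(n_1-1)}\sum_{i\ne j}\{A(U_i-\E U)\}'\tilde g_j(\theta).
\]
This has mean exactly zero. By (\ref{eq:off}) and (\ref{eq:pilot}),
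\begin{equation}\label{eq:mvar}
\Var\langle AU,\tilde g(\theta)\rangle=|A\pi|^2+\tr(A\Gamma A')+o(K).
\end{equation}

\medskip\noindent\textbf{The case $p=1$.}
Here $\hat\theta-\theta=\langle U,\tilde g(\theta)\rangle/\langle U,\tilde B\rangle$. The denominator is $H(1+o_p(1))$ by (\ref{eq:ustat}) and (\ref{eq:pilot}). The numerator is centered with variance $(H+\Lambda)(1+o(1))$. By Lemma~\ref{lem:basic}, $V^*(1)=(H+\Lambda)/H^2$. So the normalized error is the sum of an $o_p(1)$ term and a variable with second moment $1+o(1)$. Since $\ell_M$ is bounded and Lipschitz, the claim follows.

\medskip\noindent\textbf{The case $p\ge2$.}
Now $\rho=1$, and the $A_l$ are bounded by Lemma~\ref{lem:matrix}(a). Let $J$ have rows $J_l=(A_l\pi)'\Pi$, and put
\[
\Xi_{lk}=(A_l\pi)'(A_k\pi)+\tr(A_l\Gamma A_k')+\eta K\,1\{l=k\}.
\]
These matrices have fixed dimensions and are $O(K)$, and $\Xi\succeq\eta KI$. By (\ref{eq:ustat}) and (\ref{eq:pilot}), $\hat J=J+o_p(K)$ and $\hat\Xi=\Xi+o_p(K)$. Applying (\ref{eq:mvar}) to linear combinations of the $A_l$ gives $\Var(\hat m(\theta))\preceq\Xi$ for large $n$.

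Apply Lemma~\ref{lem:matrix}(a) with $(\tilde H,\tilde\Gamma)$ to the matrix $\Pi H^{-1/2}\tilde H^{1/2}=\Pi+o(\sqrt K)$. With Lemma~\ref{lem:matrix}(c), this yields
\[
2J_lb_l-\Xi_{ll}\ge q(b_l)-\eta K-o(K).
\]
Let $\mathcal J=J'\Xi^{-1}J$. For a unit vector $b$, choose $l$ with $|b-b_l|\le\eta$. The function $q$ is a minimum of quadratic forms of norm at most $CK$, so $|q(b)-q(b_l)|\le C\eta K$. For large $n$, therefore,
\[
b'\mathcal Jb=\max_w\,(2w'Jb-w'\Xi w)\ge2J_lb-\Xi_{ll}\ge(1-C\eta)\,q(b).
\]
For small $\eta$ this gives $\mathcal J\succeq KI/C$ and
\[
c'\mathcal J^{-1}c=\max_{b\ne0}\frac{(b'c)^2}{b'\mathcal Jb}\le(1+C\eta)V^*(c).
\]
Since $\hat m(0)=\hat m(\theta)+\hat J\theta$,
\[
c'(\hat\theta-\theta)=c'\mathcal J^{-1}J'\Xi^{-1}\hat m(\theta)+o_p(K^{-1/2}).
\]
The leading term is centered with variance at most $c'\mathcal J^{-1}c$, and $V^*(c)$ is of exact order $1/K$. We conclude as for $p=1$. \qed

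\section{Proof of Theorem \ref{thm:gel}}

(a) The inequality and the case $H=r\Lambda$, which includes $p=1$, were shown in the proof of Lemma~\ref{lem:basic}. In the Kronecker case write $\Gamma=\Lambda\otimes\Gamma_0$ with $\tr\Gamma_0=1$, and take $S=H\otimes\Gamma_0$. Then $S:\Gamma=(H:\Lambda)\otimes\Gamma_0$, so $\mathcal I(S)=\Vg^{-1}$.

(b) Let $K$ be even, with $K\to\infty$ and $K/n\to0$. Let $\Delta_1$ and $\Delta_2$ be the projections on the two halves of the coordinates of $\R^K$. Put
\[
\Gamma_1=\begin{pmatrix}1.8&0\\0&0.2\end{pmatrix},\quad
\Gamma_2=\begin{pmatrix}0.2&0\\0&1.8\end{pmatrix},\quad
H=K\begin{pmatrix}1&0.9\\0.9&1\end{pmatrix},\quad
c=\begin{pmatrix}3.7\\3.9\end{pmatrix}.
\]
Each unit belongs to group $j\in\{1,2\}$ with probability $1/2$. Its instruments are $z=\sqrt2\,\Delta_j\sigma$, where $\sigma$ is a vector of independent random signs. Fix any $\Pi$ with $\Pi'\Pi=H$, and set
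\[
x=\Pi'z/\sqrt n+v,\qquad y=x'\theta+\varepsilon .
\]
Given $j$ and $z$, the errors $v\sim\mathrm N(0,\Gamma_j)$ and $\varepsilon\sim\mathrm N(0,1)$ are independent. Both assumptions hold for large $n$, with $\rho=1$ and bounded $\zeta$. We have $\Omega=I$, $D=0$ and $\Gamma=\sum_j\Gamma_j\otimes\Delta_j+o(1)$. By Lemma~\ref{lem:matrix}(c) we may drop the $o(1)$. Let $\Lambda_j=K\Gamma_j/2$, so that $\Lambda=\Lambda_1+\Lambda_2=KI_2$.

For $S\in\mathcal S(H)$, let $H_j=\tau\{(I_2\otimes\Delta_j)S(I_2\otimes\Delta_j)\}$. Then $H_j\succeq0$ and $H_1+H_2=H$. Restricting (\ref{eq:var}) to $A=\sum_j\alpha_j'\otimes\Delta_j$ gives $q(b)\ge q^\circ(b)$, where
\[
q^\circ(b)=b'Hb-\max_{\substack{H_1,H_2\succeq0\\H_1+H_2=H}}\ \sum_{j=1}^2\min_{\alpha_j}\{(b-\alpha_j)'H_j(b-\alpha_j)+\alpha_j'\Lambda_j\alpha_j\}.
\]
Taking $\alpha_1=\alpha_2$ shows that $q^\circ(b)\ge b'\Vg^{-1}b$. Hence
\[
V^*(c)\le V^\circ=\max_b\{2b'c-q^\circ(b)\}\le c'\Vg c .
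\]
By scaling, the ratio $V^\circ/(c'\Vg c)$ does not depend on $K$. It remains to show that it is not $1$.

Suppose that it is. Then $q^\circ(b)=b'\Vg^{-1}b$ at $b=\Vg c$. So for some split $(H_1,H_2)$, the pooled minimizer $\alpha=(H+\Lambda)^{-1}Hb=H^{-1}c$ minimizes each of the two terms. The first-order condition for $j=1$ is $H_1(b-\alpha)=\Lambda_1\alpha$, which implies
\[
(b-\alpha)'\Lambda_1\alpha=(b-\alpha)'H_1(b-\alpha)\ge0 .
\]
But $\alpha=(1,3)'/K$, so $\Lambda_1\alpha=(0.9,0.3)'$. Also $b-\alpha=H^{-1}\Lambda\alpha$ is a positive multiple of $(-1.7,2.1)'$. The inner product of $(-1.7,2.1)'$ and $(0.9,0.3)'$ is $-0.9$, a contradiction. \qed

\section*{References}
\small
\begin{list}{}{\leftmargin1.5em\itemindent-1.5em\itemsep0pt}
\item Anderson, T.~W., N.~Kunitomo and Y.~Matsushita (2010). On the asymptotic optimality of the LIML estimator with possibly many instruments. \emph{Journal of Econometrics} 157, 191--204.
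\item Anderson, W.~N. and R.~J. Duffin (1969). Series and parallel addition of matrices. \emph{Journal of Mathematical Analysis and Applications} 26, 576--594.
\item Andrews, I. and A.~Mikusheva (2022). Optimal decision rules for weak GMM. \emph{Econometrica} 90, 715--748.
\item Angrist, J.~D., G.~W. Imbens and A.~B. Krueger (1999). Jackknife instrumental variables estimation. \emph{Journal of Applied Econometrics} 14, 57--67.
\item Assaraf, R. and M.~Caffarel (1999). Zero-variance principle for Monte Carlo algorithms. \emph{Physical Review Letters} 83, 4682--4685.
\item Bekker, P.~A. (1994). Alternative approximations to the distributions of instrumental variable estimators. \emph{Econometrica} 62, 657--681.
\item Chamberlain, G. (1987). Asymptotic efficiency in estimation with conditional moment restrictions. \emph{Journal of Econometrics} 34, 305--334.
\item Chamberlain, G. (2007). Decision theory applied to an instrumental variables model. \emph{Econometrica} 75, 609--652.
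\item Chamberlain, G. and G.~Imbens (2004). Random effects estimators with many instrumental variables. \emph{Econometrica} 72, 295--306.
\item Chao, J.~C. and N.~R. Swanson (2005). Consistent estimation with a large number of weak instruments. \emph{Econometrica} 73, 1673--1692.
\item Chioda, L. and M.~Jansson (2009). Optimal invariant inference when the number of instruments is large. \emph{Econometric Theory} 25, 793--805.
\item Gill, R.~D. and B.~Y. Levit (1995). Applications of the van Trees inequality: a Bayesian Cram\'er--Rao bound. \emph{Bernoulli} 1, 59--79.
\item Hahn, J. (2002). Optimal inference with many instruments. \emph{Econometric Theory} 18, 140--168.
\item Han, C. and P.~C.~B. Phillips (2006). GMM with many moment conditions. \emph{Econometrica} 74, 147--192.
\item Hausman, J.~A., W.~K. Newey, T.~Woutersen, J.~C. Chao and N.~R. Swanson (2012). Instrumental variable estimation with heteroskedasticity and many instruments. \emph{Quantitative Economics} 3, 211--255.
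\item Kleibergen, F. (2005). Testing parameters in GMM without assuming that they are identified. \emph{Econometrica} 73, 1103--1123.
\item Koles\'ar, M. (2018). Minimum distance approach to inference with many instruments. \emph{Journal of Econometrics} 204, 86--100.
\item Lugosi, G. and S.~Mendelson (2019). Mean estimation and regression under heavy-tailed distributions: a survey. \emph{Foundations of Computational Mathematics} 19, 1145--1190.
\item Mikusheva, A. and L.~Sun (2022). Inference with many weak instruments. \emph{Review of Economic Studies} 89, 2663--2686.
\item Newey, W.~K. and F.~Windmeijer (2009). Generalized method of moments with many weak moment conditions. \emph{Econometrica} 77, 687--719.
\end{list}

\end{document}
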